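\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\CB}{\mathcal B}
\newcommand{\CO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline\partial}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Contact instantons and Legendrian barriers]
{Contact instanton annuli and Legendrian barriers\\ in closed contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use contact instantons with Legendrian boundary condition to prove that every
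closed contact manifold, with any contact form, contains Legendrian barriers: for
each $\eps>0$ there is a closed embedded Legendrian $B$ such that every closed
Legendrian has a Reeb chord of length at most $\eps$ to itself or to $B$. Barriers
with short chords were known, as singular complexes, in star-shaped hypersurfaces
of $\R^4$ and in prequantization bundles. We show that $B$ can be chosen in any
Legendrian isotopy class, and that the least volume of a barrier has order
$\eps^{-1-n/2}$ in dimension $2n+1$. The chords arise as limits of long annuli, one
boundary of which follows a moving Legendrian unknot. We also show that the
skeleton of a page of an open book is a barrier for all contact forms at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove an existence theorem for Reeb chords which
holds for every closed Legendrian in every closed contact manifold. Throughout,
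$(M,\lambda)$ is a closed connected manifold of dimension $2n+1\ge 3$ with a
contact form.

Arnold's chord conjecture \cite{arnold} asks for a Reeb chord from a closed
Legendrian to itself. It was proved by Mohnke \cite{mohnke} for boundaries of
subcritical Stein domains, by Hutchings and Taubes \cite{HT} in dimension three,
and recently for further special classes of manifolds \cite{BC,GZ,shelukhin}.
Opshtein and Schlenk \cite{OS} discovered a quantitative relative of this
statement, which is a contact analogue of Biran's Lagrangian barriers
\cite{biran}. If the chord may also end on one fixed Legendrian set, then its
length can be made as small as one wishes, \emph{uniformly in the Legendrian from
which it starts}.

\begin{defn}
A compact set $B\subset M$ is an \emph{$\eps$-barrier} for $\lambda$ if every
closed Legendrian submanifold $\Lambda\subset M$ has a Reeb chord from $\Lambda$ to
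$\Lambda\cup B$ of length at most $\eps$.
\end{defn}

One cannot require the chord to end on $B$ when $B$ is Legendrian and $\eps$ is
small, since $\Lambda$ may be a tiny unknot in general position.

Opshtein and Schlenk construct Legendrian graphs which are barriers in star-shaped
hypersurfaces of $\R^4$ \cite[Theorem 5]{OS}. Opshtein \cite{opshtein} constructs
barriers in prequantization bundles by lifting Lagrangian skeleta. These barriers
are explicit, but they are not submanifolds. Rabah \cite{rabah} obtains the same
alternative for relatively spin Legendrians in certain contact type hypersurfaces,
assuming a generation criterion for the ambient Fukaya category. For the flat
$S^*T^n$ he finds a smooth link, with no bound stated for the length of the chord.
All three papers rely on global properties of a symplectic manifold associated to
$M$, and they leave open whether a general contact manifold has Legendrian
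barriers. Such a manifold need not be fillable, and its symplectization may contain
displaceable closed exact Lagrangians \cite{murphy}.

Our main result answers this question and determines the size of the smallest
barrier. Here $\vol$ is the $n$-dimensional volume for a fixed metric on $M$.

\begin{thm}[Existence and Size of Barriers]\label{thm:main}
There are constants $C,\eps_0>0$ such that the following hold for
$0<\eps\le\eps_0$.
\begin{enumerate}
\item There is an $\eps$-barrier $B$ which is a disjoint union of at most
$C\eps^{-n-1}$ standard Legendrian unknots and satisfies
$\vol(B)\le C\eps^{-1-n/2}$.
\item Every $\eps$-barrier $B$ which is a finite union of submanifolds of dimension
at most $n$ satisfies $\vol(B)\ge C^{-1}\eps^{-1-n/2}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:class}
For every $\eps>0$, every closed Legendrian submanifold of $M$ is Legendrian
isotopic to an $\eps$-barrier.
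\end{thm}

The contact structure may be overtwisted and the form may be degenerate. Nothing is
assumed about the topology, the volume or the curvature of $\Lambda$. In particular
the same barrier serves for all images of $\Lambda$ under the Reeb flow, which
gives the first of the following consequences.

\begin{cor}\label{cor:main}
\begin{enumerate}
\item If $B$ is an $\eps$-barrier and $\Lambda$ has no chord to itself of length at
most $\eps$, then every interval $(s,s+\eps]$ with $s\ge0$ contains the length of a
chord from $\Lambda$ to $B$.
\item Let $M\to Y$ be a prequantization bundle and let $k\ge1$. There is an
immersed Lagrangian sphere in $Y$ which meets every closed connected Lagrangian
submanifold over which the holonomy group has order at most $k$.
\end{enumerate}
\end{cor}

Next we explain the method. In \cite{oh:bdy}, Oh studies the contact instanton
equation
\[
\delbar^\pi w=0,\qquad d(w^*\lambda\circ j)=0
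\]
for maps into $M$ with Legendrian boundary condition. His key observation is that
this condition is a real boundary condition for the scalar Cauchy--Riemann equation
satisfied by $w^*\lambda$. It forces the asymptotic charge to vanish, so that a
long strip with bounded gradient and small $\pi$-energy is close to a Reeb chord
\cite[Theorem 1.6]{oh:bdy}. This requires neither nondegeneracy nor a filling. We
apply it to annuli which have one boundary on $\Lambda$ and the other on a
Legendrian that moves in a family of the following kind.

\begin{defn}
A \emph{sweeping family} is a submersion $f:X\times S\to M$, where $X$ and $S$ are
closed connected manifolds, such that each $f(x,\cdot)$ is a Legendrian embedding.
We write $F_x$ for its image. For $v\in T_xX$ and for a path $c$ in $X$ we put
\[
\|v\|=\max_{p\in S}|\lambda(df_{(x,p)}(v,0))|,\qquad \ell(c)=\int\|\dot c\|.
\]
For a closed Legendrian $\Lambda$ we put
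$\hbar=\min\{T(M),T(\Lambda),\inf_xT(F_x)\}$. Here $T(M)$ is the infimum of the
periods of closed Reeb orbits, and $T(\Lambda)$ is the infimum of the lengths of
chords from $\Lambda$ to itself.
\end{defn}

\begin{thm}[Covering Theorem]\label{thm:cover}
Let $f$ be a sweeping family and let $Z\subset X$ be finite. Suppose that $X$ is
covered by open sets $U_1,\dots,U_m$ which admit smooth maps
$h_i:U_i\times[0,1]\to X$ with
\[
h_i(x,0)=x,\qquad h_i(x,1)\in Z,\qquad \ell(h_i(x,\cdot))\le\delta .
\]
If $\Lambda$ is a closed Legendrian and $2m\delta<\hbar$, then there are $x\in Z$
and $b\in\R$ such that $|b|\le 2m\delta$ and
$\phi^b(\Lambda)\cap F_x\ne\emptyset$.
\end{thm}

Theorem \ref{thm:main} (1) follows by taking for $f$ a family of unknots
parametrized by the unitary frames of the contact distribution, and for $Z$ a fine
net. The number $m$ stays bounded as the net is refined.

\begin{rem}
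Several ingredients have a history. The exclusion of bubbles by their energy is due
to Hofer \cite{hofer} and, for half-planes, to Abbas \cite{abbas}. Deforming
constant solutions goes back to Gromov \cite{gromov}, and a perturbation which is
switched on for a long time and then switched off is used in \cite{oh:mrl}. Annuli
appear in Abouzaid's generation criterion \cite{abouzaid}. Theorem \ref{thm:cover}
is akin to the approximation of exact Lagrangians by cones of cotangent fibers in
\cite{ABC,GVZ}, although its proof uses no Floer complex. What we add is a degree
argument over the parameter space $X$, in which one excursion is made for each set
of a Lusternik--Schnirelmann type cover.
\end{rem}

The barriers above depend on $\lambda$. For a fixed length scale and a singular
barrier, this dependence can be removed, again in every closed contact manifold.

\begin{thm}\label{thm:skeleton}
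There are a compact set $L\subset M$, which is a finite union of isotropic
submanifolds, and a constant $C$ such that $L$ is a $(C\max g)$-barrier for
$g\lambda$ for every smooth function $g>0$.
\end{thm}

The set $L$ is the skeleton of a page of an open book. This complement is proved
by Mohnke's method and is independent of the rest of the paper. None of our results
decides whether the chord ends on $\Lambda$, so they do not prove the chord
conjecture itself.

The paper is organized as follows. Section \ref{sec:massless} treats instantons of
zero $\pi$-energy and bubbles. In Section \ref{sec:annuli} we establish a priori
estimates and an existence result for annuli, and in Section \ref{sec:long} we
deduce Theorem \ref{thm:cover}. Section \ref{sec:barriers} contains the proofs of
Theorems \ref{thm:main} and \ref{thm:class} and of Corollary \ref{cor:main}.
Section \ref{sec:forms} contains that of Theorem \ref{thm:skeleton}. Two elementary
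facts on Legendrians are proved in the appendix.

\bigskip
\noindent{\bf Convention:}
\begin{itemize}
\item $R_\lambda$ is the Reeb vector field, $\phi^t$ is its flow, and
$\pi:TM\to\xi=\ker\lambda$ is the projection along $R_\lambda$.
\item A chord of length $T$ from $A$ to $A'$ is a trajectory $\phi^t(y)$,
$0\le t\le T$, with $T>0$, $y\in A$ and $\phi^T(y)\in A'$.
\item Closed Legendrians are nonempty and embedded, and may be disconnected. The
numbers $T(M)$ and $T(\Lambda)$ lie in $(0,\infty]$.
\item We fix a complex structure $J$ on $\xi$ compatible with $d\lambda$, and use
the metric $d\lambda(\pi\,\cdot,J\pi\,\cdot)+\lambda\otimes\lambda$ on $M$.
\end{itemize}

\section{Massless contact instantons and the energy gap}\label{sec:massless}

The results of this section are known \cite{hofer,abbas,oh:bdy}. We give the short
proofs in the form in which we need them.

\subsection{Energy and compactness}

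All our domains $\Sigma$ carry a flat conformal coordinate $\tau+it$. An
\emph{exact instanton} is a pair $u=(a,w):\Sigma\to\R\times M$ with
$\delbar^\pi w=0$ and $w^*\lambda\circ j=da$, that is,
\begin{equation}\label{eq:inst}
\pi w_\tau+J\pi w_t=0,\qquad a_\tau=\lambda(w_t),\qquad a_t=-\lambda(w_\tau).
\end{equation}
Equivalently $u_\tau+\widetilde Ju_t=0$, where $\widetilde J$ extends $J$ by
$\widetilde J\del_a=R_\lambda$. This allows us to quote the elliptic theory of
\cite{MS}. A bound for $dw$ is a bound for $du$. For a smooth nondecreasing
function $\varphi:\R\to[0,1]$ we have
\begin{equation}\label{eq:density}
u^*d(\varphi(a)\lambda)=
\big(\varphi'(a)|\nabla a|^2+\varphi(a)|\pi w_\tau|^2\big)\,d\tau\wedge dt\ \ge 0.
\end{equation}
The $\pi$-energy and Hofer's energy are
\[
E^\pi(u)=\int_\Sigma w^*d\lambda\ \le\
E(u)=\sup_\varphi\int_\Sigma u^*d(\varphi(a)\lambda).
\]
Both are conformally invariant and do not change when a constant is added to $a$.
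By \eqref{eq:density}, both are lower semicontinuous under $C^\infty_{\rm loc}$
convergence, and $E(u)=0$ only if $u$ is constant. We use two standard facts.

\smallskip\noindent{\bf (Compactness)} Let $u_\nu$ be exact instantons on domains
exhausting $\Sigma$, with $|dw_\nu|$ uniformly bounded. Suppose that on each
boundary component the value of $w_\nu$ at $\tau$ lies in a closed Legendrian
$F_\nu(\tau)$, and that these families converge in $C^\infty_{\rm loc}$. After
adding constants to $a_\nu$, a subsequence converges in $C^\infty_{\rm loc}$. This
is \cite[Theorem B.4.2]{MS}, applied to the graphs of $u_\nu$ after straightening
their totally real boundary conditions.

\smallskip\noindent{\bf (Rescaling)} If instead $|dw_\nu|$ tends to infinity at
some points, then \cite[Lemma 4.6.4]{MS} gives nearby points and radii $r_\nu\to0$
with the following property. The values $G_\nu$ of $|dw_\nu|$ at the new points
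satisfy $r_\nu G_\nu\to\infty$, and $|dw_\nu|\le 2G_\nu$ on the $r_\nu$-balls around
them. Dilating these balls by $G_\nu$ and applying compactness, we obtain a
nonconstant exact instanton with bounded gradient on $\C$ or on the closed upper
half-plane $\HH$.

\subsection{Vanishing of the charge}

The case of the strip in the next lemma is Oh's argument
\cite[Section 6]{oh:bdy}.

\begin{lem}\label{lem:massless}
Let $u=(a,w)$ be an exact instanton on $\Sigma$ with bounded gradient and
$E^\pi(u)=0$. Suppose that $w$ maps each boundary component to a Legendrian.
\begin{enumerate}
\item If $\Sigma=\R\times[0,1]$ or $\R\times\R/\Z$, then
$w(\tau,t)=\phi^{bt}(y)$ for some $y\in M$ and $b\in\R$, and $E(u)=|b|$.
\item If $\Sigma=\C$ or $\HH$, then $u$ is constant or $E(u)=\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $dw=w^*\lambda\otimes R_\lambda$ and $d(w^*\lambda)=0$. On the universal
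cover write $w^*\lambda=d\theta$. Then $\phi^{-\theta}(w)$ is a constant $y$, and
$a+i\theta$ is holomorphic by \eqref{eq:inst}. Its derivative
\[
\lambda(w_t)+i\lambda(w_\tau)
\]
is bounded, and it is real on the boundary by the Legendrian condition. By Schwarz
reflection and Liouville's theorem it is a constant $b$. This constant is real if
there is a boundary. It is also real on the cylinder, where $a$ is periodic in $t$.

In case (1) we may therefore take $\theta=bt$, and $a=b\tau+\text{const}$. Hence
$E(u)=\sup_\varphi\int_\R\varphi'(a)b^2\,d\tau=|b|$. In case (2), if $b\neq0$ then
$a$ is a nonconstant affine function whose level sets have infinite length, and
$E(u)=\infty$ by \eqref{eq:density}.
\end{proof}

\begin{lem}[Energy gap]\label{lem:gap}
Let $u$ be a nonconstant exact instanton with bounded gradient. If its domain is
$\C$, then $E(u)\ge T(M)$. If its domain is $\HH$ and its boundary lies on a closed
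Legendrian $F$, then $E(u)\ge T(F)$.
\end{lem}

\begin{proof}
We may assume $E(u)<\infty$. Then $E^\pi(u)>0$ by Lemma \ref{lem:massless} (2).
Write $u$ in the coordinates $e^{2\pi(\tau+it)}$ on $\C\setminus\{0\}$, or
$e^{\pi(\tau+it)}$ on $\HH\setminus\{0\}$. In these coordinates the gradient is
bounded for $\tau\ge0$. Otherwise rescaling at points with $\tau\to\infty$ would
give a nonconstant plane or half-plane with bounded gradient, $E^\pi=0$ and
$E<\infty$, contrary to Lemma \ref{lem:massless} (2).

The translates of $u$ by some sequence $\tau_\nu\to\infty$ therefore converge to an
instanton with $E^\pi=0$. By Lemma \ref{lem:massless} (1) it has the form
$\phi^{bt}(y)$. Since $\lambda$ vanishes on $F$, Stokes' formula gives
\[
b=\lim_\nu\int_0^1\lambda(w_t)(\tau_\nu,t)\,dt=E^\pi(u)\in(0,E(u)].
\]
So there is a closed orbit, respectively a chord of $F$, of length at most $E(u)$.
\end{proof}

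\section{Annuli with moving Legendrian boundary condition}\label{sec:annuli}

Fix a sweeping family $f$ and a closed Legendrian $\Lambda$. For $l\ge1$ and a
smooth loop $c:\R/l\Z\to X$, we consider exact instantons $u=(a,w)$ on
$A_l=\R/l\Z\times[0,1]$ with
\begin{equation}\label{eq:bvp}
w(\tau,0)\in\Lambda,\qquad w(\tau,1)\in F_{c(\tau)},\qquad a(0,0)=0.
\end{equation}
We call them \emph{annuli over $c$}.

\subsection{A priori estimates}

\begin{lem}\label{lem:energy}
Every annulus over $c$ satisfies $E(u)\le\ell(c)$.
\end{lem}

\begin{proof}
We have $\lambda(w_\tau)=0$ along $t=0$. Along $t=1$ write
$w=f(c(\tau),p(\tau))$. Since $F_{c(\tau)}$ is Legendrian,
$|\lambda(w_\tau)|=|\lambda(df(\dot c,0))|\le\|\dot c\|$. By Stokes' formula,
\[
\int_{A_l}u^*d(\varphi(a)\lambda)
=-\int_{t=1}\varphi(a)\lambda(w_\tau)\,d\tau\le\ell(c).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:gradient}
Consider a set of loops $c$, with arbitrary periods $l\ge1$, whose derivatives of
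each order are uniformly bounded and for which $\sup\ell(c)<\hbar$. Then $|dw|$ is
uniformly bounded for all annuli over these loops.
\end{prop}

\begin{proof}
Otherwise we apply rescaling. By the derivative bounds and the compactness of $X$,
a subsequence of the rescaled loops converges to a constant $x\in X$. We obtain a
nonconstant plane, or a nonconstant half-plane with boundary on $\Lambda$ or on
$F_x$. It has bounded gradient, and its energy is less than $\hbar$ by Lemma
\ref{lem:energy}. This contradicts Lemma \ref{lem:gap}.
\end{proof}

\subsection{Existence of annuli}

\begin{prop}\label{prop:exist}
Let $c_{s,x}:\R/l\Z\to X$ be loops which depend smoothly on
$(s,x)\in[0,1]\times X$, with $c_{0,x}\equiv x$ and $\sup\ell(c_{s,x})<\hbar$. Then
there is an annulus over $c_{1,x}$ for some $x\in X$.
\end{prop}

\begin{proof}
Suppose not. Let $d=\dim X$. The map $f$ is a proper submersion to a connected
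manifold, hence a fiber bundle. Therefore
\[
N=f^{-1}(\Lambda)\subset X\times S
\]
is a nonempty closed manifold of dimension $d+n-(n+1)=d-1$. We will construct a
compact manifold with boundary $N$ which retracts onto $N$.

\smallskip\emph{Step 1: the section.} Let $\CB$ be the space of triples $(s,x,u)$,
where $s\in[0,1)$, $x\in X$, and $u\in W^{3,2}(A_l,\R\times M)$ satisfies
\eqref{eq:bvp} for $c_{s,x}$. Such maps $u$ are of class $C^1$. Locally in $(s,x)$,
diffeomorphisms of $M$ depending on $(s,x,\tau,t)$ identify the boundary conditions
with fixed ones. So $\CB$ is a Hilbert manifold with boundary $\del\CB=\{s=0\}$.
The formula
\[
\Upsilon(s,x,u)=u_\tau+\widetilde Ju_t
\]
defines a smooth section of the bundle with fibers $W^{2,2}(u^*T(\R\times M))$. It
is Fredholm, because the boundary conditions are totally real
\cite[Theorem C.1.10]{MS}. Its zeros are smooth. The zero set is compact by
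Proposition \ref{prop:gradient}, because there are no annuli for $s=1$.

By Lemma \ref{lem:energy}, the zeros with $s=0$ are the constant maps $u=(0,y)$
with $y\in\Lambda\cap F_x$. Writing $y=f(x,p)$ identifies the set of these zeros
with $N$.

\smallskip\emph{Step 2: the constants are regular.} Consider the linearization of
$\Upsilon|_{\del\CB}$ at $(x,p)\in N$. A Cauchy--Riemann operator on an annulus
with constant totally real boundary conditions has index zero
\cite[Theorem C.1.10]{MS}. The parameter $x$ adds $d$ to the index and the
normalization of $a$ subtracts one. So the index is $d-1$.

An element of the kernel consists of $v\in T_xX$ and a $\widetilde J_y$-holomorphic
map $\zeta:A_l\to\R\oplus T_yM$ such that
\[
\zeta(\tau,0)\in\R\oplus T_y\Lambda,\qquad
\zeta(\tau,1)\in(\R\oplus T_yF_x)+df(v,0),
\]
and such that the $\R$-component of $\zeta(0,0)$ vanishes. The constant symplectic
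form $\omega=(da\wedge\lambda+d\lambda)_y$ is compatible with $\widetilde J_y$, and
both boundary conditions are affine Lagrangian subspaces for it. A primitive of
$\omega$ is exact on each of them. Hence $\int\zeta^*\omega=0$ and $\zeta$ is
constant. Thus $\zeta=(0,df(v,\dot p))$ for a unique $\dot p\in T_pS$, and
$(v,\dot p)\in TN$. The kernel therefore has dimension $d-1$, and the linearization
is surjective.

\smallskip\emph{Step 3: perturbation.} By compactness and Step 2, there are smooth
sections $e_1,\dots,e_k$ which vanish near $\del\CB$ and span the cokernel at every
zero of $\Upsilon$. Near $\Upsilon^{-1}(0)\times\{0\}$, the solutions of
$\Upsilon=\sum q_je_j$ in $\CB\times\R^k$ form a finite-dimensional manifold, whose
boundary is an open subset of $N\times\R^k$. Choose a compact neighborhood of
$\Upsilon^{-1}(0)\times\{0\}$ in this manifold. If $q$ is a small regular value of
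the projection to $\R^k$, then the fiber over $q$ misses the frontier of the
neighborhood. The part of the fiber inside the neighborhood is thus a compact
manifold with boundary $N$. Discarding its closed components, we obtain a compact
$d$-manifold $\mathcal M\subset\CB$ with $\del\mathcal M=N$.

\smallskip\emph{Step 4: the retraction.} Choose a connection on the fiber bundle
$f$. Given $(s,x,u)\in\CB$, there is a unique $p\in S$ with
$f(c_{s,x}(0),p)=w(0,1)$. Transport the point $(c_{s,x}(0),p)$ along the $C^1$ path
$t\mapsto w(0,1-t)$. This path ends on $\Lambda$, so the result lies in $N$. We
have defined a continuous map $\CB\to N$ which is the identity on $N$.

The fundamental class of $N$ with coefficients in $\Z/2$ vanishes in $\mathcal M$.
By Step 4 it then vanishes in $N$, which is absurd.
\end{proof}

\section{Subsequence convergence of long annuli to Reeb chords}\label{sec:long}

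In general $X$ cannot be deformed into the finite set $Z$. We can, however, deform
the constant loops to loops each of which spends a long time at a point of $Z$.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Choose smooth functions $\rho_i:X\to[0,1]$ with compact support in $U_i$ such that
$\max_i\rho_i\equiv1$. Choose a smooth nondecreasing function $\kappa$ with
$\kappa=0$ on $(-\infty,\frac12]$ and $\kappa=1$ on $[1,\infty)$. For an integer
$\nu\ge1$ put
\[
l_\nu=\nu^2+2,\qquad \kappa_\nu(\tau)=\kappa(\tau)\kappa(l_\nu-\tau).
\]
We define loops of period $ml_\nu$ by
\[
c^\nu_{s,x}\big((i-1)l_\nu+\tau\big)=h_i\big(x,s\rho_i(x)\kappa_\nu(\tau)\big),
\qquad 0\le\tau\le l_\nu,\quad 1\le i\le m,
\]
where the right-hand side means $x$ if $x\notin U_i$. These loops depend smoothly
on $(s,x)$, and $c^\nu_{0,x}\equiv x$. Their derivatives are bounded independently
of $\nu$. Each of the $m$ excursions runs forth and back along part of a track of
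$h_i$, so
\[
\ell(c^\nu_{s,x})\le2m\delta<\hbar .
\]

Proposition \ref{prop:exist} gives an annulus $u_\nu$ over $c^\nu_{1,x_\nu}$ for
some $x_\nu$. The gradients of these annuli are uniformly bounded by Proposition
\ref{prop:gradient}. After passing to a subsequence, there are $i$ and $x\in Z$
such that $\rho_i(x_\nu)=1$ and $h_i(x_\nu,1)=x$ for all $\nu$. The domain of
$u_\nu$ then contains a strip of length $\nu^2$ whose two sides are mapped to
$\Lambda$ and $F_x$. Divide it into $\nu$ strips of length $\nu$. By Lemma
\ref{lem:energy}, one of them has $\pi$-energy at most $2m\delta/\nu$.

Center these strips at $\tau=0$ and pass to a limit. We obtain an exact instanton
on $\R\times[0,1]$ with boundary on $\Lambda$ and $F_x$, with bounded gradient,
$E^\pi=0$ and $E\le2m\delta$. By Lemma \ref{lem:massless} (1) it has the form
$\phi^{bt}(y)$ with $|b|=E\le2m\delta$. Here $y\in\Lambda$ and $\phi^b(y)\in F_x$.
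\end{proof}

\section{Construction and size of barriers}\label{sec:barriers}

On $\R^{2n}\times\R$, with coordinates $(\eta,z)$ and with the standard symplectic
form $\omega_0$ on $\R^{2n}$, we put
\[
\lambda_0=dz+\tfrac12\omega_0(\eta,d\eta),\qquad D_r(\eta,z)=(r\eta,r^2z).
\]
Then $D_r^*\lambda_0=r^2\lambda_0$. Let $W\subset\R^{2n+1}$ be the standard unknot,
the Legendrian lift of the Whitney sphere. It has exactly one chord, and we scale
it so that this chord has length one. All constants in this section are independent
of the small parameter $r$.

\subsection{A sweeping family of unknots}

Let $\Pi:X\to M$ be the unitary frame bundle of $\xi$, with a fixed Riemannian
metric, and let $d=\dim X$. There are a ball $\CO\subset\R^{2n+1}$ about the origin
and embeddings
\[
\Phi_x:\CO\to M,\qquad \Phi_x^*\lambda=\lambda_0,\qquad \Phi_x(0)=\Pi(x),
\]
which depend smoothly on $x\in X$. Indeed, the map $e_x(\eta)=\exp(x\eta)$ pulls
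$d\lambda$ back to a form which equals $\omega_0$ at the origin. Moser's argument
with the radial homotopy operator reparametrizes $e_x$, smoothly in $x$, so that
$e_x^*\lambda=\frac12\omega_0(\eta,d\eta)+dk_x$ with $k_x(0)=0$. We put
$\Phi_x(\eta,z)=\phi^{z-k_x(\eta)}(e_x(\eta))$. Define
\[
f_r:X\times W\to M,\qquad f_r(x,p)=\Phi_x(D_rp),
\]
and give $X$ the Riemannian metric
\[
|v|_r^2=r^{-4}\lambda(d\Pi v)^2+r^{-2}|d\Pi v|^2+|v|^2 .
\]

\begin{lem}\label{lem:family}
For small $r>0$, the map $f_r$ is a sweeping family with $T(F_x)=r^2$,
$\vol(F_x)\le C_1r^n$ and $\|v\|\le C_1r^2|v|_r$.
\end{lem}

\begin{proof}
As $r\to0$, the map $f_r$ converges in $C^1$ to the submersion
$(x,p)\mapsto\Pi(x)$. A Reeb trajectory starting on $F_x$ stays in $\Phi_x(\CO)$ for
a time independent of $r$, so $T(F_x)$ is the length $r^2$ of the chord of $D_rW$.
The volume bound holds because $D_r$ has norm at most $r$.

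For $v\in T_xX$, the vector field $Y_v=(d\Phi_x)^{-1}\del_v\Phi_x$ on $\CO$
preserves $\lambda_0$. The function $H_v=\lambda_0(Y_v)$ therefore satisfies
$dH_v=-d\lambda_0(Y_v,\cdot)$. Since $d\Phi_x(Y_v(0))=d\Pi v$, we have
\[
H_v(0)=\lambda(d\Pi v),\qquad |dH_v(0)|\le C|d\Pi v| .
\]
The second derivatives of $H_v$ near the origin are at most $C|v|$. Taylor's
formula gives
\[
\|v\|=\max_{D_rW}|H_v|\le|\lambda(d\Pi v)|+C'r|d\Pi v|+C'r^2|v|
\le C_1r^2|v|_r .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:net}
For small $r$ there are $Z$, $U_i$ and $h_i$ as in Theorem \ref{thm:cover} with
$2m\delta\le r^2/3$ and $\#Z\le C_2r^{-2n-2}$.
\end{lem}

\begin{proof}
We first construct charts in which the metrics $|\cdot|_r$ are uniformly Euclidean.
For $\zeta\in\CO$, let $s_x(\zeta)$ be the parallel transport of the frame $x$ along
$t\mapsto\Phi_x(t\zeta)$ for a fixed unitary connection. Choose a Euclidean norm on
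$\mathfrak u(n)$ whose closed unit ball is embedded by $\exp$. Then
\[
\Psi_x(\zeta,A)=s_x(D_r\zeta)\exp A
\]
embeds the closed unit ball of $\R^{2n+1}\times\mathfrak u(n)=\R^d$ in $X$, and
$\Psi_x(0)=x$. As $r\to0$, the pullback of $|\cdot|_r^2$ converges uniformly to the
sum of $\lambda_0^2$, a positive definite form in $d\eta$, and a positive definite
form in $dA$. This sum is a metric. So there is $Q\ge1$, independent of $x$ and $r$,
such that $d\Psi_x$ distorts lengths by a factor of at most $Q$.

Write $B(x,\rho)$ for the open balls of $|\cdot|_r$. If $\rho<1/Q$, then
$B(x,\rho)$ lies between the images under $\Psi_x$ of the Euclidean balls of radii
$\rho/Q$ and $Q\rho$. Its volume is thus within a factor $Q^{2d}$ of that of a
Euclidean $\rho$-ball. Put $m=\lceil5^dQ^{4d}\rceil$ and fix $\rho$ with
\[
0<5\rho<1/Q,\qquad 4mC_1Q^2\rho\le1/3 .
\]
Let $Z$ be a maximal set of points with mutual distances at least $2\rho$. The
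$\rho$-balls about these points are disjoint, and $(X,|\cdot|_r)$ has volume
$O(r^{-2n-2})$. This bounds $\#Z$.

The balls $B(x,2\rho)$, $x\in Z$, cover $X$. If $B(x',2\rho)$ meets $B(x,2\rho)$,
then $B(x',\rho)\subset B(x,5\rho)$. Comparing volumes, each ball of the cover meets
at most $m$ balls of the cover, itself included. We can therefore color these balls
with $m$ colors so that balls of the same color are disjoint. Let $U_i$ be the
union of the balls of color $i$, and let $h_i$ contract each $B(x,2\rho)$ radially
in the chart $\Psi_x$. The tracks have $|\cdot|_r$-length at most $2Q^2\rho$. By
Lemma \ref{lem:family} we may take $\delta=2C_1Q^2\rho r^2$, and then
$2m\delta\le r^2/3$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
Let $r^2=\eps$ be small, and in particular less than $T(M)$. Take $Z$ from Lemma
\ref{lem:net}. By Lemma \ref{lem:sard} we can choose numbers
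$t_x\in(\eps/3,2\eps/3)$, $x\in Z$, one after another so that the unknots
$\phi^{t_x}(F_x)$ are pairwise disjoint. Let $B$ be their union. It has
$O(\eps^{-n-1})$ components, each of volume $O(\eps^{n/2})$.

Suppose that $\Lambda$ has no chord to itself of length at most $\eps$. Then
$\hbar=\eps>2m\delta$. Theorem \ref{thm:cover} gives $y\in\Lambda$, $x\in Z$ and
$|b|\le\eps/3$ with $\phi^b(y)\in F_x$. Hence $\phi^{b+t_x}(y)\in B$, and
$0<b+t_x<\eps$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
We work in a single chart $(\CO,\lambda_0)$, where we may compute volumes in the
Euclidean metric. Consider the Heisenberg product
\[
(\eta,z)(\eta',z')=\big(\eta+\eta',\,z+z'-\tfrac12\omega_0(\eta,\eta')\big).
\]
Its left translations preserve $\lambda_0$ and Lebesgue measure, and $D_r$ is an
automorphism. Let $V$ be a closed ball containing $(\eta,z)W$ for all $|\eta|\le1$
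and $0\le z\le1$. Put $r^2=2\eps$.

Fix a smaller ball $\CO'\Subset\CO$, and choose a maximal family of points
$\gamma_k\in\CO'$ for which the sets $V_k=\gamma_kD_rV$ are pairwise disjoint. By
maximality the sets $\gamma_kD_r(VV^{-1})$ cover $\CO'$. So there are at least
$cr^{-2n-2}$ of them, with $c>0$.

For $|\eta|\le r$, the shortest chord of the Legendrian $\gamma_k(\eta,0)D_rW$ has
length $2\eps$. It must therefore have a chord to $B$ of length at most $\eps$.
This chord is a vertical segment in $V_k$. Writing $\operatorname{pr}$ for the
projection to $\R^{2n}$, we conclude that the image of
\[
(B\cap V_k)\times D_rW\to\R^{2n},\qquad
(y,p)\mapsto\operatorname{pr}(y)-\operatorname{pr}(p),
\]
contains a ball of radius $r$. The Jacobian of this map is at most one, and
$\vol(D_rW)=O(r^n)$. Hence $\vol(B\cap V_k)\ge c'r^n$. Summing over $k$ gives
$\vol(B)\ge cc'r^{-n-2}$, which is the assertion.
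\end{proof}

\subsection{Prescribing the isotopy class}

\begin{proof}[Proof of Theorem \ref{thm:class}]
We may assume that $\eps$ is small. Cover the $(\eps/2)$-barrier of Theorem
\ref{thm:main} by finitely many closed discs $\Delta_k$, say two hemispheres for
each component. By Lemma \ref{lem:sard} there are $t_k\in(0,\eps/2)$ such that the
discs $\phi^{t_k}(\Delta_k)$ are pairwise disjoint. Every compact set which contains
these discs is an $\eps$-barrier. Choose the same number of disjoint discs in the
given Legendrian. By Lemma \ref{lem:discs}, a contact isotopy carries them to the
discs $\phi^{t_k}(\Delta_k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), apply the definition of a barrier to $\phi^s(\Lambda)$, whose chords to
itself have the same lengths as those of $\Lambda$. For (2), let the Reeb flow have
period one, and let $B$ be a Legendrian sphere which is a $\frac1{2k}$-barrier.
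Over a Lagrangian as in the statement the connection is flat. A horizontal leaf is
a closed Legendrian $\Lambda$ with $T(\Lambda)\ge1/k$, so it has a chord to $B$.
The Lagrangian therefore meets the projection of $B$, which is an immersed
Lagrangian sphere.
\end{proof}

\section{The case with varying contact form}\label{sec:forms}

We recall two known results. The first is the existence of open books with
Weinstein pages \cite{giroux,HH}, in the form given in \cite{CM} and
\cite[Section 2]{HS}. There are an open book $\theta:M\setminus K\to\R/2\pi\Z$ and a
contact form $\beta$ for $\xi$ on $M\setminus K$ such that:
\begin{itemize}
\item $d\theta(R_\beta)>0$;
\item on a tubular neighborhood $K\times D^2$ with polar coordinates $(r,\theta)$
we have $\beta=d\theta+\beta_K/r^2$, where $\beta_K$ is a contact form on $K$;
\item the page $P=\theta^{-1}(0)$ with the form $\beta_P=\beta|_P$ is a Weinstein
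manifold of finite type.
\end{itemize}
The skeleton $L\subset P$ consists of the points whose forward Liouville trajectory
does not tend to $K$. It is compact and is a finite union of isotropic
submanifolds.

The second is Chekanov's theorem \cite{chekanov}, in the following special case. If
the periods of the Liouville form on a closed Lagrangian in $P\times\R^2$ lie in
$A\Z$, where $A>0$, then its displacement energy is at least $A$.

The idea that the complement of $L$ is small, because its compact subsets can be
pushed off the page, comes from \cite{CM,HS}. We combine it with the Lagrangian of
\cite{mohnke}.

\begin{proof}[Proof of Theorem \ref{thm:skeleton}]
Let $SM\subset T^*M$ be the symplectization, with its tautological form. Over
$M\setminus K$ we write its points as $\sigma\beta$ with $\sigma>0$. The function
$\sigma$ extends continuously by zero over $K$. Near $K$ we have
$R_\beta=\del_\theta$, so the return time of $R_\beta$ to $P$ has a finite maximum
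$\tau_0$. The flow of $R_\beta$ identifies $M\setminus\overline P$ with an open
subset of $P\times(0,\tau_0)$, on which $\beta=dt+\beta_P$. If $\mathcal Z^s$ is the
Liouville flow of $P$, then
\begin{equation}\label{eq:embed}
(p,t,\sigma)\mapsto(\mathcal Z^{\log\sigma}(p),t,\sigma)
\end{equation}
embeds the part of $SM$ over $M\setminus\overline P$ in
$(P\times\R^2,\beta_P+\sigma\,dt)$ and preserves the primitives.

Suppose that $\Lambda$ has no chord of $g\lambda$ to $\Lambda\cup L$ of length at
most $T$. Put $\sigma_0=\max g\cdot\sup(\lambda/\beta)$. It suffices to show
$T\le\tau_0\sigma_0$.

Send $(y,s,t)\in\Lambda\times(0,1)\times(0,T)$ to the covector $sg\lambda$ at the
image of $y$ under the time-$t$ Reeb flow of $g\lambda$. This is an injective
immersion, and it pulls the tautological form back to $s\,dt$. Given $0<A<T$,
restrict it to the product of $\Lambda$ with an embedded loop enclosing area $A$.
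We obtain a closed Lagrangian $\mathcal L\subset SM$ with periods in $A\Z$. It lies
over $M\setminus L$, and $\sigma\le\sigma_0$ on it.

Extend $\overline P$ across $K$ to the open hypersurface
$\Gamma=\overline P\cup\{\theta=\pi,\ r<r_0\}$. On $P$ its characteristic foliation
is directed by the Liouville field. Near $K$, the smooth contact form $r^2\beta$
restricts to $\beta_K$ on $\Gamma$. So the foliation is nonsingular there, and its
leaves are the diameters which cross $K$. Let $H$ be the product of a defining
function of $\Gamma$, on a tubular neighborhood, with a compactly supported cutoff
which is nonnegative and equals one near $\overline P$. The contact flow of $H$
preserves $\Gamma$ and follows its characteristic foliation. At the zeros of $H$
outside $\Gamma$ we have $dH=0$.

Choose the sign of $H$ so that its flow follows the Liouville field on $P$. Then
every point of $\overline P\setminus L$ enters $\Gamma\setminus\overline P$ in
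finite time and stays there. Let $\widehat H$ be the homogeneous Hamiltonian on $SM$
which generates the lift $\psi^s$ of this flow. By compactness there is $s_0$ such
that $\psi^{s_0}$ takes the part of $\mathcal L$ over $\Gamma$ to a set over
$\Gamma\setminus\overline P$. Over $P$, the trajectories of $\psi^s$ are
characteristics of $\{t=0\}$. By formula \eqref{eq:embed}, used now for $|t|$ small,
$\mathcal Z^{\log\sigma}(p)$ is constant along them. Hence $\sigma$ does not increase
along trajectories over $\overline P$.

Choose $\chi:\R\to[0,1]$, smooth and supported in $[-1,1]$, with $\chi(0)=1$. Put
\[
\mathcal L_\delta=
\big\{\psi^{s_0\chi(\widehat H(q)/\delta)}(q)\ :\ q\in\mathcal L\big\}.
\]
This is the image of $\mathcal L$ under the Hamiltonian flow of a function of
$\widehat H$, so it is a Lagrangian with periods in $A\Z$. It lies over
$M\setminus\overline P$. It also lies in a compact set independent of $\delta$, on
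which $\sigma\le\sigma_1$, say.

A limit point of $\mathcal L_\delta$ as $\delta\to0$ lies in $\mathcal L$, or on the
forward trajectory of a point of $\mathcal L$ where $\widehat H=0$. Such a
trajectory is constant or lies over $\Gamma$. So every limit point either has
$\sigma\le\sigma_0$ or lies over $\Gamma\setminus\overline P$, where $t=\pi$. Given
$\mu>0$, it follows that for small $\delta$ the map \eqref{eq:embed} takes
$\mathcal L_\delta$ into $P\times\Omega$, where
\[
\Omega=\big([0,\tau_0]\times[0,\sigma_0+\mu]\big)\cup
\big([\pi-\mu,\pi+\mu]\times[0,\sigma_1]\big).
\]
The set $\Omega$ is a topological disc, so the displacement energy of a compact
subset of $P\times\Omega$ is at most the area of $\Omega$. Chekanov's theorem gives
$A\le\tau_0(\sigma_0+\mu)+2\mu\sigma_1$. Letting $\mu\to0$ and $A\to T$, we obtain
$T\le\tau_0\sigma_0$.
\end{proof}

\appendix

\section{Reeb translates and Legendrian discs}

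Both lemmas below are standard.

\begin{lem}\label{lem:sard}
Let $F,F'\subset M$ be compact Legendrian submanifolds, possibly with boundary.
Then $\{t\in\R:\phi^t(F)\cap F'\ne\emptyset\}$ has measure zero.
\end{lem}

\begin{proof}
Since $\lambda$ vanishes on $TF'$, there is a smooth function $k$ on $M$ with $k=0$
and $dk=\lambda$ at all points of $F'$. The map $(y,t)\mapsto\phi^t(y)$ on
$F\times\R$ pulls $\lambda$ back to $dt$. So if $\phi^t(y)\in F'$, then $(y,t)$ is a
critical point of the function $t-k(\phi^t(y))$, with critical value $t$. Now apply
Sard's theorem.
\end{proof}

\begin{lem}\label{lem:discs}
Any two Legendrian embeddings in $M$ of a finite disjoint union of closed $n$-discs
differ by a contact isotopy.
\end{lem}

\begin{proof}
Legendrian isotopies of such a union extend to contact isotopies, by
\cite[Theorem 2.6.2]{geiges} with the Hamiltonian cut off near the discs. Since $M$
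is connected, contact isotopies act transitively on tuples of distinct points. So
we may assume that the centers of corresponding discs agree. Shrink the discs along
themselves until they lie deep inside disjoint Darboux charts about the centers. In
such a chart, a small disc $e$ with $e(0)=0$ is joined to its linearization by the
Legendrian isotopy $D_{1/s}\,e(s\,\cdot)$, $0\le s\le1$. Finally, the space of
linear isotropic injections $\R^n\to\R^{2n}$ is connected, because
$\operatorname{Sp}(2n,\R)$ acts transitively on it.
\end{proof}

\end{document}
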